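\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Space}{\mathsf{Space}}
\newcommand{\Samp}{\mathsf{Samples}}
\newcommand{\Gap}{\mathsf{Gap}}
\newcommand{\SMALL}{\textsc{small}}
\newcommand{\BIG}{\textsc{large}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

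\title{Perfect $L_2$ Sampling Is Universal for Monotone Norms\\ in Turnstile Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A norm on $\R^n$ is monotone if increasing the magnitude of a coordinate never decreases the norm. B\l{}asiok et al.\ (STOC 2017) determined the turnstile space complexity of the monotone norms that are invariant under permutations, and asked for a generic method that handles other norms. We show that perfect $L_2$ sampling is such a method for \emph{every} monotone norm, up to polynomial overhead. If any one-pass turnstile algorithm gives a $D$-approximation in $s$ bits, then $\tO(s^3/\eps^5)$ non-adaptive perfect $L_2$ samples from randomly reweighted copies of the input give a $(1+\eps)D$-approximation. A sample costs polylogarithmic space, so the streaming complexity of a monotone norm is polynomially equivalent to its sample complexity.

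With logarithmically many rounds of sampling, a similar simulation works for all problems that depend only on the approximate magnitudes of the coordinates. As applications, we extend two known results for frequency moments to all monotone norms: estimation on a subset of coordinates revealed after the stream, and the passage from $F_2$ to higher moments. We also turn lower bounds for non-adaptive property testing into turnstile lower bounds.
\end{abstract}

\section{Introduction}
A turnstile stream presents a vector $x\in\Z^n$ as a sequence of updates $(i,\Delta)$, each of which adds a positive or negative integer $\Delta$ to $x_i$. An algorithm reads the updates once and must answer a question about $x$ from a memory much smaller than $n$. Since the work of Alon, Matias, and Szegedy~\cite{AMS99}, a central question has been which norms of $x$ can be estimated in this way.

Sampling is one of the main tools for such estimates. A perfect $L_p$ sampler returns an index $i$ with probability $|x_i|^p/\|x\|_p^p$, up to a polynomially small additive error. These samplers are now known for every $p>0$~\cite{JW18,WXZ25}, and their applications have been found one problem at a time. We ask how far the tool reaches: what can a turnstile algorithm estimate that a sampler cannot? We study this question for the following class.

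\begin{definition}[Monotone norm]
A norm $N$ on $\R^n$ is \emph{monotone} if $N(x)\le N(y)$ whenever $|x_i|\le|y_i|$ for all $i\in[n]$. A \emph{$D$-approximation} to $N(x)$ is a number in $[N(x),D\cdot N(x)]$.
\end{definition}

The class contains all symmetric norms, cascaded norms, group norms with overlapping groups, and submodular norms~\cite{PRS23}. It also contains the weight of a maximum matching or a maximum cut in a graph with edge weights $|x_e|$.

One parameter $M$, typically $\poly(n)$, bounds all numbers in the paper. We assume that $M$ exceeds a large constant, that $n$, $D$, and $10/\eps$ are at most $M$, and that $1\le N(e_i)\le M$ for every standard basis vector $e_i$. A stream is \emph{admissible} if it has at most $M^{14}$ updates, each of magnitude at most $M^{14}$. The notation $\tO(\cdot)$ hides powers of $\log M$. We compare streaming algorithms with the following model.

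\begin{definition}[Sampling estimator]
A \emph{sampling query} is a vector $(w_0,\ldots,w_n)$ with entries in $[M^{-40},M^{40}]$. Its answer on $x\in\R^n$ is an independent random index $i\in\{0,\ldots,n\}$, drawn with probability
\[
\frac{w_i^2x_i^2}{\sum_{j=0}^n w_j^2x_j^2},\qquad\text{where }x_0=1.
\]
We call the index $0$ the \emph{anchor}. A \emph{sampling estimator} chooses a random list of queries, which may be correlated, before it sees any answer. Its output is computed from the queries and their answers.
\end{definition}

An answer is an $L_2$ sample from a reweighted copy of $x$. The anchor is there because $L_2$ samples alone do not reveal the scale of $x$.

Let $\Space(N,D)$ be the least number of bits with which a one-pass algorithm gives a $D$-approximation with probability $2/3$ on every admissible stream. Let $\Samp(N,D)$ be the least number of queries with which a sampling estimator does so on the frequency vector of every admissible stream. Both measures are non-uniform: fixed tables and computation time are not charged.

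\subsection{Related Work}
\paragraph{Samplers.}
Approximate $L_p$ samplers for $p\le2$ were developed in \cite{MW10,AKO11,JST11}, and Jayaram and Woodruff~\cite{JW18} made them perfect in polylogarithmic space. Woodruff, Xie, and Zhou~\cite{WXZ25} gave perfect samplers for $p>2$ in $\tO(n^{1-2/p})$ space. They obtained them by rejection sampling from perfect $L_2$ samples, and used them to estimate moments of a subset named after the stream. Their use of $L_2$ sampling as a black box is our starting point. More recent work improves the update time~\cite{SWZ25,WZ26}.

\paragraph{Norm estimation.}
The space complexity of $\ell_p$ norms is known up to polylogarithmic factors~\cite{AMS99,BJKS04,CKS03,IW05}, and there are results for cascaded norms~\cite{JW09,AKO11} and subset norms~\cite{BKY18}. Two general theorems are closest to ours.

B\l{}asiok, Braverman, Chestnut, Krauthgamer, and Yang~\cite{BBCKY17} characterized every symmetric norm, up to $\poly(\eps^{-1}\log n)$ factors, by a concentration parameter. Their algorithm counts the coordinates of each magnitude, and these counts determine the norm only under permutation symmetry. They asked whether a generic method can approximate any norm in near-optimal space.

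Andoni, Krauthgamer, and Razenshteyn~\cite{AKR15} showed that a norm with an $s$-bit sketch of approximation $D$ embeds into $\ell_{0.99}$ with distortion $O(sD)$. This holds for all norms, but the resulting algorithm loses a factor $O(s)$ in the approximation. The same loss appears when the embedding is used to build adversarially robust algorithms~\cite{GLWYZ26}.

\paragraph{Normal forms for turnstile algorithms.}
Li, Nguyen, and Woodruff~\cite{LNW14} showed that turnstile algorithms that handle very long streams can be replaced by linear sketches. This can fail on restricted streams~\cite{KP20}. Fourier analysis gives versions for modular updates~\cite{HLY19} and for streams of polynomial length~\cite{JLY26}. These theorems place no restriction on what the sketch measures.

\subsection{Our Contributions}
\paragraph{Monotone norms.}
Our main result is that sampling can replace every turnstile algorithm for a monotone norm, with almost no loss in the approximation.

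\begin{theorem}\label{thm:main}
For every monotone norm $N$, every $D\ge1$, and every $\eps\in(0,1)$,
\[
\Samp\big(N,(1+\eps)D\big)=O\left(\frac{\Space(N,D)^3\log^3M}{\eps^5}\right)
\quad\text{and}\quad
\Space(N,D)=O\left(\Samp(N,D)\log^4M\right).
\]
\end{theorem}

In particular, a monotone norm has $(1+\eps)$-approximations in $\poly(1/\eps,\log M)$ space for all $\eps$ if and only if it has them from $\poly(1/\eps,\log M)$ samples. To our knowledge, this is the first characterization of $(1+\eps)$-approximation that covers all monotone norms. The main step, Theorem~\ref{thm:tester}, applies to real linear sketches of unlimited precision with arbitrary decoders. Table~\ref{tab:summary} compares the known general results.

\begin{table}[htb]
\centering\small
\begin{tabular}{|l|l|l|l|}\hline
Work & Class & Characterized by & Loss in approximation\\\hline
\cite{BBCKY17} & Symmetric norms & Modulus of concentration & $1+\eps$\\\hline
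\cite{AKR15} & All norms & Embedding into $\ell_{0.99}$ & $O(s)$\\\hline\hline
This paper & Monotone norms & Non-adaptive $L_2$ samples & $1+\eps$\\\hline
\end{tabular}
\caption{General characterizations for norm estimation with $s$ bits}
\label{tab:summary}
\end{table}

Theorem~\ref{thm:main} does not settle the question of \cite{BBCKY17} in full. Its overhead is cubic, and we do not know whether it can be made near-linear. The distribution of the weights comes from the minimax theorem, and we give no efficient way to compute it. Two other restrictions are inherent, because samples do not see signs. The norm must be monotone, and the given algorithm must handle vectors with negative entries. For instance, the cascaded norm $\ell_2(\ell_1)$ is easy on non-negative matrices, where it is the $\ell_2$ norm of the row sums, but it needs polynomial space in general~\cite{JW09}.

\paragraph{General problems.}
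We use convexity only to choose the weights in advance. If the weights may depend on earlier answers, then any algorithm can be simulated on a slightly perturbed input.

\begin{theorem}\label{thm:general}
Fix a constant $\delta>0$, let $M$ be large enough in terms of $\delta$, and let $K=2M^6$. For every $s$-bit turnstile algorithm $\calA$ and every $\eps\in(0,1)$, there is an algorithm that makes $\tO(s^2/\eps^4)$ sampling queries in $O(\log M)$ adaptive rounds and has the following property. On every $x\in[-M,M]^n$, its output is within total variation distance $\delta$ of the output of $\calA$ on a random admissible stream. This stream is independent of the coins of $\calA$, and its frequency vector $x'$ satisfies
\[
\Big|\,|x'_i|/K-|x_i|\,\Big|\le\eps|x_i|+1/M\qquad\text{for all }i\in[n].
\]
\end{theorem}

The output of $\calA$ is arbitrary here, so the theorem covers search problems as well as estimation.

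\paragraph{Lower bounds.}
Theorem~\ref{thm:main} turns query lower bounds into space lower bounds.

\begin{theorem}\label{thm:lower}
Let $\eps\in(0,1)$ be a constant, let $M=\poly(n)$, and let $\calP\subseteq\{0,1\}^n$ be non-empty. Suppose that estimating the Hamming distance from a string to $\calP$ within $\eps n$ requires reading $q$ non-adaptively chosen bits. Then there is a monotone norm $N_\calP$ on $\R^{2n}$, within a factor $2$ of $\ell_1$, such that $\Space(N_\calP,1+\eps/20)=\tilde\Omega(q^{1/3})$.
\end{theorem}

Since $q$ can be $\Omega(n)$, embedding distortion does not determine the cost of a $(1+\eps)$-approximation, even among monotone norms.

\paragraph{Application to subsets.}
Let $x_Q$ be the vector $x$ with the coordinates outside $Q$ set to zero. It was shown in \cite{WXZ25} that $\|x_Q\|_p$ can be estimated when $Q$ is revealed only after the stream. This extends to every monotone norm, although the bound of \cite{WXZ25} is sharper for $\ell_p$ itself.

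\begin{theorem}\label{thm:subset}
Let $N$ be a monotone norm, let $s=\Space(N,D)$, and let $\alpha\in(0,1]$. There is a turnstile algorithm with $\tO(s^3/(\alpha^2\eps^5))$ bits that receives a set $Q\subseteq[n]$ after the stream. For each fixed $Q$ with $N(x_Q)\ge\alpha N(x)$, it gives a $(1+\eps)D$-approximation to $N(x_Q)$ with probability $2/3$.
\end{theorem}

\paragraph{Application to powers.}
Let $|x|^p$ be the vector with entries $|x_i|^p$. An algorithm for $N$ cannot be run on $|x|^p$ directly, since this vector is not linear in the updates. Samplers remove that obstacle.

\begin{theorem}\label{thm:power}
Let $M=\poly(n)$, let $N$ be a monotone norm, and let $s=\Space(N,D)$. For every constant $p>0$, there is a turnstile algorithm that gives a $(1+\eps)D$-approximation to $N(|x|^p)$ with probability $2/3$ and uses $\tO\big(s^3\eps^{-5}\,n^{\max\{0,1-1/p\}}\big)$ bits.
\end{theorem}

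For $N=\ell_2$, the quantity $N(|x|^p)^2$ is the frequency moment $F_{2p}$, so the exponent of $n$ cannot be improved in general~\cite{BJKS04,CKS03}.

\subsection{Motivation and Applications}
\paragraph{Data without symmetry.}
Coordinates often stand for different things, such as edges of a network or features in overlapping groups. An objective that reflects this structure is not invariant under permutations, but it is often monotone. For such a norm, our result says that a search for a polylogarithmic-space algorithm can be limited to a choice of weights and a statistical test.

\paragraph{Reusing samplers.}
An arbitrary sketch answers the one question it was built for. Samples can be filtered after the stream, and one sampler can be exchanged for another. Theorems~\ref{thm:subset} and~\ref{thm:power} use these two freedoms. The first is useful when a range is queried, or when some records are withdrawn after the data has been collected.

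\subsection{Preliminaries}
We write $x\odot y$ for the entrywise product, and apply $|x|$, $x^2$, and $\sqrt v$ entrywise. The symbol $\sigma$ denotes a vector of independent uniform signs, and $g,g'$ denote independent standard Gaussian vectors. For symmetric matrices, $B\preceq C$ means that $C-B$ is positive semidefinite. A monotone norm satisfies $N(\sigma\odot x)=N(x)$, and our normalization gives $\|x\|_\infty\le N(x)\le nM\|x\|_\infty$.

An $s$-bit algorithm has at most $2^s$ states after each update and may read a random string for free. A \emph{linear sketch} with $k$ rows is a random pair $(A,F)$, where $A$ is a real matrix with at most $k$ rows and $F$ is a possibly randomized measurable decoder. Its output on $z$ is $F(Az)$. Changing the basis of the row space, we may assume that $A$ has at least one row and that its rows are orthonormal.

We use the following samplers.
\begin{theorem}[\cite{JW18,WXZ25}]\label{thm:samplers}
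Fix $p>0$ and $c>0$, and consider turnstile streams on $n$ coordinates whose length and updates are bounded by $\poly(n)$. There is an algorithm that, on $x\ne0$, fails with probability at most $\delta$ and otherwise returns each $i$ with probability $|x_i|^p/\|x\|_p^p\pm n^{-c}$. It uses $O(\log^3n\log\frac1\delta)$ bits if $p\le2$, and $\tO(n^{1-2/p}\log\frac1\delta)$ bits if $p>2$.
\end{theorem}

Most of our work concerns a decision problem.
\begin{definition}[Gap problem and testers]
For $D>1$, the problem $\Gap(D)$ is to answer \SMALL{} if $N(x)\le1$ and \BIG{} if $N(x)\ge D$, where $x\in\R^n$. A \emph{$(\lambda,m)$-tester} chooses a random $w\in\{\frac1n,\frac2n,\ldots,M^4\}^n$ and asks the query $(1,w)$ a total of $m$ times. If the anchor appears fewer than $\lambda$ times, it answers \BIG. Otherwise it decides from $w$ and the samples up to the $\lambda$-th anchor.
\end{definition}

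Stopping at the $\lambda$-th anchor makes the counts conditionally independent.
\begin{lemma}\label{lem:poisson}
Repeat the query $(1,w)$ on $x$ until the anchor has appeared $\lambda$ times, and let $c_i$ be the number of appearances of $i\in[n]$. The expected number of draws is $\lambda(1+\|w\odot x\|_2^2)$. Moreover, there is a positive random variable $G$ with mean $1$ and variance $1/\lambda$, whose law does not depend on $w$ or $x$, such that given $G$ the $c_i$ are independent Poisson variables with means $\lambda Gw_i^2x_i^2$.
\end{lemma}
\begin{proof}
Each draw is the anchor with probability $1/(1+\|w\odot x\|_2^2)$, which gives the first claim. For the second, realize the draws as the arrivals of independent Poisson processes, with rate $1$ for the anchor and rate $w_i^2x_i^2$ for index $i$. Let $\lambda G$ be the time of the $\lambda$-th anchor.
\end{proof}

\section{From Linear Sketches to Samples}\label{sec:tester}
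This section contains the main argument. We start from a linear sketch for the gap problem and build a tester.

Since the norm ignores signs and tolerates small perturbations, we may apply the sketch to a copy of $x$ with random signs and Gaussian noise. The sketch then learns little more than the matrix $\sum_ix_i^2a_ia_i^\top$, where $a_i$ is the $i$-th column of $A$. Sampling by leverage scores would reproduce this matrix. The difficulty is that the leverage scores depend on $x$. A sketch can cancel large coordinates and inspect what lies beneath them, while a sampler with fixed weights keeps returning the large ones.

We deal with this by fixing an input distribution and adding \emph{other small inputs from the same distribution} as noise. By convexity, a scaled-down average of $O(k)$ such inputs barely changes the norm. A sketch with $k$ rows has only $k$ directions, so this noise usually covers the directions that a fresh input would use. The noise is known in advance, and it therefore supplies weights that are chosen without looking at $x$. The minimax theorem then removes the input distribution.

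Averaging many inputs, at the cost of a factor equal to their number, also appears in \cite{AKR15}. The exchangeability argument that we use to bound leverage scores is adapted from \cite{CLMMPS15}. Gaussian noise is standard in lower bounds for linear sketches, for example \cite{ANPW13}.

\subsection{Simulating a Sketch}
Fix a matrix $A$ with at most $k$ rows and with columns $a_1,\ldots,a_n$, and fix $\eta\in(0,1)$. For $v\in\R^n_{\ge0}$ and a positive definite matrix $B$, let $\Sigma(v)=\sum_iv_ia_ia_i^\top$, and let $\calD_B(v)$ be the law of
\[
A\big(\sqrt v\odot(\sigma+\eta g)\big)+B^{1/2}g'.
\]
Equivalently, it is the law of $A(\sqrt v\odot\sigma)$ plus an independent centered Gaussian with covariance $B+\eta^2\Sigma(v)$. The first lemma says that this law hardly changes when $v$ is replaced by an estimate from samples.

\begin{lemma}\label{lem:simulate}
Let $C=B+\eta^2\Sigma(v)$ and $\ell_i=a_i^\top C^{-1}a_i$. Suppose that $w_i>0$ and $w_i^2\ge\ell_i$ for all $i$. Let $c_i$ be independent Poisson variables with means $\lambda w_i^2v_i$. Put $\hat v_i=c_i/(\lambda w_i^2)$, $\hat C=B+\eta^2\Sigma(\hat v)$, and $\kappa=k/(\lambda\eta^2)$. Then:
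\begin{enumerate}
\item[(i)] $\E\|C^{-1/2}\hat CC^{-1/2}-I\|_F^2\le\kappa$.
\item[(ii)] The law obtained by drawing $\hat v$ and then drawing from $\calD_B(\hat v)$ is within total variation distance $3\sqrt\kappa$ of $\calD_B(v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\E\hat v_i=v_i$ and $\Var(\hat v_i)=v_i/(\lambda w_i^2)$. Since $\eta^2\Sigma(v)\preceq C$,
\begin{equation}\label{eq:variance}
\sum_i\ell_i^2\Var(\hat v_i)\le\frac1\lambda\sum_iv_i\ell_i=\frac1\lambda\tr\big(C^{-1}\Sigma(v)\big)\le\kappa.
\end{equation}
Let $R=C^{-1/2}\hat CC^{-1/2}-I=\eta^2\sum_i(\hat v_i-v_i)C^{-1/2}a_ia_i^\top C^{-1/2}$. The terms are independent and centered, so $\E\|R\|_F^2=\eta^4\sum_i\ell_i^2\Var(\hat v_i)\le\kappa$. This proves (i).

For (ii), we may assume $\kappa\le1$. We first replace the covariance $\hat C$ by $C$. If $\|R\|_F\le\frac12$ and $R$ has eigenvalues $r_j$, then the Kullback--Leibler divergence of $\calN(0,\hat C)$ from $\calN(0,C)$ is $\frac12\sum_j(r_j-\ln(1+r_j))\le\frac12\|R\|_F^2$. By Pinsker's inequality, the two Gaussians are within distance $2\|R\|_F$, and this bound is trivial if $\|R\|_F>\frac12$. By (i), the replacement costs at most $2\sqrt\kappa$.

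Next we replace $\hat v$ by $v$ one coordinate at a time, following Lindeberg's method. Fix a measurable function $f$ with values in $[0,1]$, and let
\[
H(u)=\E f\big(A(\sqrt u\odot\sigma)+C^{1/2}g'\big)\qquad\text{for }u\in\R^n_{\ge0}.
\]
Fix all coordinates of $u$ except the $i$-th. As a function of $u_i$, we can write $H$ as $h(u_i)=\psi(\sqrt{u_i})$, where $\psi$ is even and is an average of functions $r\mapsto\E f(b\pm ra_i+C^{1/2}g')$.

Differentiating the Gaussian density four times in the direction $C^{-1/2}a_i$, whose length is $\sqrt{\ell_i}$, produces the Hermite polynomial $Z^4-6Z^2+3$ of a standard Gaussian $Z$. Its second moment is $24$, so $|\psi^{(4)}|\le5\ell_i^2$. Because $\psi$ is even, $\psi'(0)=\psi'''(0)=0$. Therefore, for $r>0$,
\[
h'(r^2)=\frac12\int_0^1\psi''(tr)\,dt,\qquad
|h''(r^2)|=\frac1{4r}\left|\int_0^1t\,\psi'''(tr)\,dt\right|\le\frac{5\ell_i^2}{12}.
\]
The first formula shows that $h'$ is continuous at $0$. Taylor's theorem on $[0,\infty)$ now gives $|\E h(\hat v_i)-h(v_i)|\le\frac14\ell_i^2\Var(\hat v_i)$. The coordinates of $\hat v$ are independent, so summing over $i$ and using \eqref{eq:variance} gives $|\E H(\hat v)-H(v)|\le\kappa/4$. The total distance is at most $2\sqrt\kappa+\kappa/4\le3\sqrt\kappa$.
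\end{proof}

\subsection{Choosing the Weights}
Let $\eps\in[1/M,1]$, and suppose that a linear sketch with $k$ rows solves $\Gap(D)$ with error at most $0.01$ on every input. Let $\mu$ be a finitely supported distribution on the inputs of $\Gap((1+\eps)D)$. Let $\mu_0$ be $\mu$ conditioned on $N(x)\le1$, or the point mass at $0$ if this event has probability zero. We set
\[
L=2400k,\qquad\gamma=\frac{\eps}{3200},\qquad\beta=\frac{\gamma}{nM},\qquad\eta=\frac{\eps}{16\sqrt{2\ln(200n)}},
\]
\[
\tau=\frac{5L^2}{\gamma^2},\qquad\lambda=\left\lceil\frac{90000k}{\eta^2}\right\rceil,\qquad m=\lceil100\lambda(1+\tau)\rceil.
\]
Thus $m=O(k^3\eps^{-4}\log n)$. The tester for $\mu$ is Algorithm~\ref{alg:tester}.

\begin{algorithm}[htb]
\caption{Tester for $\Gap((1+\eps)D)$ on the input distribution $\mu$}
\label{alg:tester}
\begin{algorithmic}[1]
\Require Sampling access to $x\in\R^n$
\Ensure \SMALL{} or \BIG
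\State Draw the sketch $(A,F)$
\State For $t\in[L]$, independently draw $x^t\sim\mu_0$ and signs $\sigma^t$, and let $u^t\gets\sigma^t\odot x^t$
\State $B\gets\beta^2I+\frac{\gamma^2}{L^2}\sum_{t\in[L]}(Au^t)(Au^t)^\top$
\State Let $w_i$ be the least positive multiple of $1/n$ with $w_i^2\ge a_i^\top B^{-1}a_i$
\State Draw $m$ samples with the query $(1,w)$
\If{the anchor appears fewer than $\lambda$ times} \Return \BIG \EndIf
\State Let $c_i$ be the count of $i$ before the $\lambda$-th anchor, and let $\hat v_i\gets c_i/(\lambda w_i^2)$
\State Draw $y\sim\calD_B(\hat v)$ and \Return $F\big(y/(1+\eps/4)\big)$
\end{algorithmic}
\end{algorithm}

Since $\|a_i\|_2\le1$ and $B\succeq\beta^2I$, we have $w_i\le1/\beta+1/n\le M^4$. So this is a $(\lambda,m)$-tester. We now show that its weights are not too large on a typical small input.

\begin{lemma}\label{lem:weights}
If $x\sim\mu_0$ is independent of the choices in lines 1 and 2, then $\Pr[\|w\odot x\|_2^2>\tau]\le0.01$.
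\end{lemma}
\begin{proof}
Fix $A$. Let $u^0=\sigma\odot x$ for fresh signs $\sigma$, and let $b_t=\frac\gamma LAu^t$ for $0\le t\le L$. These vectors are independent and identically distributed. The matrix
\[
B_+=B+b_0b_0^\top=\beta^2I+\sum_{t=0}^Lb_tb_t^\top
\]
is a symmetric function of them, and $\sum_{t=0}^Lb_t^\top B_+^{-1}b_t\le k$. Hence $\E[b_0^\top B_+^{-1}b_0]\le k/L$. Let $X=b_0^\top B^{-1}b_0$. The Sherman--Morrison formula gives $b_0^\top B_+^{-1}b_0=X/(1+X)$, so
\[
\Pr[X>1]\le2k/L.
\]

Now condition on $x$ and $B$, so that only $\sigma$ is random. Then $X=\|\sum_i\sigma_id_i\|_2^2$ for the vectors $d_i=\frac\gamma Lx_iB^{-1/2}a_i$. Its mean is $\bar X=\frac{\gamma^2}{L^2}\sum_ix_i^2\,a_i^\top B^{-1}a_i$, and its second moment is
\[
\bar X^2+2\sum_{i\ne j}\langle d_i,d_j\rangle^2\le3\bar X^2.
\]
By the Paley--Zygmund inequality, $X\ge\bar X/2$ with conditional probability at least $1/12$. It follows that $\Pr[\bar X>2]\le12\Pr[X>1]\le24k/L=0.01$.

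Finally, $w_i^2\le2a_i^\top B^{-1}a_i+2/n^2$ and $\|x\|_\infty\le1$. So $\bar X\le2$ implies $\|w\odot x\|_2^2\le4L^2/\gamma^2+2\le\tau$.
\end{proof}

The next lemma shows that the tester in effect runs the sketch on a vector with almost the same norm as $x$.

\begin{lemma}\label{lem:average}
Algorithm~\ref{alg:tester} errs with probability at most $0.1$ when $x\sim\mu$.
\end{lemma}
\begin{proof}
First consider an ideal tester that keeps sampling until the $\lambda$-th anchor appears. Fix $x$, and let $G$ be as in Lemma~\ref{lem:poisson}. With fresh standard Gaussians $h_1,\ldots,h_L$, define
\[
\xi=\frac\gamma L\sum_{t\in[L]}h_tu^t+\beta g',\qquad z=\sqrt G\,|x|\odot(\sigma+\eta g)+\xi.
\]
The law of $G$ does not depend on $w$, so $z$ is independent of $(A,F)$.

Condition on $A$, $F$, $G$, and $u^1,\ldots,u^L$. Then $A\xi$ is a centered Gaussian with covariance $B$, so $Az$ has law $\calD_B(Gx^2)$. Lemma~\ref{lem:simulate} applies with $v=Gx^2$, because $w_i^2\ge a_i^\top B^{-1}a_i\ge\ell_i$. It shows that the vector $y$ of the ideal tester is within total variation distance $3\sqrt\kappa\le0.01$ of $Az$.

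We next compare $N(z)$ with $N(x)$. Each of the three events
\[
|\sqrt G-1|\le\eps/16,\qquad\eta\|g\|_\infty\le\eps/16,\qquad N(\xi)\le\eps/16
\]
has probability at least $0.99$. The first follows from Chebyshev's inequality and $|\sqrt G-1|\le|G-1|$. The second is the Gaussian tail bound. The third follows from Markov's inequality, since $N(u^t)\le1$ and the triangle inequality give $\E N(\xi)\le\gamma+\beta nM=2\gamma$. On these events, monotonicity gives
\[
(1-\eps/16)^2N(x)-\eps/16\le N(z)\le(1+\eps/16)^2N(x)+\eps/16.
\]
Hence $N(x)\le1$ implies $N(z)\le1+\eps/4$, and $N(x)\ge(1+\eps)D$ implies $N(z)\ge(1+\eps/4)D$. So $z/(1+\eps/4)$ is an input of $\Gap(D)$ with the same answer as $x$. Adding the error of the sketch, the ideal tester errs with probability at most $0.05$.

The real tester differs from the ideal one only by sometimes answering \BIG{} early. This does no harm on large inputs. For $x\sim\mu_0$, Lemma~\ref{lem:weights} gives $\|w\odot x\|_2^2\le\tau$ with probability at least $0.99$. In that case, Lemma~\ref{lem:poisson} and Markov's inequality show that $m$ draws contain $\lambda$ anchors with probability at least $0.99$. The total error is at most $0.07$.
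\end{proof}

It remains to remove the dependence on $\mu$.

\begin{theorem}\label{thm:tester}
Let $N$ be a monotone norm and $\eps\in[1/M,1]$. Suppose that a linear sketch with $k$ rows solves $\Gap(D)$ with error at most $0.01$. Then a $(\lambda,m)$-tester with $m=O(k^3\eps^{-4}\log n)$ solves $\Gap((1+\eps)D)$ with error at most $0.1$ on every input in $\R^n$.
\end{theorem}
\begin{proof}
The parameters $\lambda$ and $m$ do not depend on $\mu$. There are finitely many deterministic $(\lambda,m)$-testers, since there are finitely many weight vectors and sample sequences. For each finite set of inputs, Lemma~\ref{lem:average} and the minimax theorem give a distribution over these testers with error at most $0.1$ on every input in the set. The distributions that work for a given input form a closed subset of a simplex, and we have shown that finitely many of these subsets always intersect. By compactness, one distribution works for all inputs.
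\end{proof}

\section{From Streaming Algorithms to Samples}\label{sec:stream}
To apply Theorem~\ref{thm:tester}, we need a real linear sketch. Reductions from streaming algorithms to linear sketches are known, and the Fourier method below is that of \cite{HLY19,JLY26}. We include a short proof of the form that we need.

\subsection{Extracting a Linear Sketch}
The idea is to begin the stream with many random vectors and to subtract their sum at the end. Given the states of the algorithm, this sum hides every shift outside a subspace of dimension $O(s)$.

\begin{lemma}\label{lem:linear}
Let $\calA$ be an $s$-bit turnstile algorithm and let $K=2M^6$. There is a linear sketch with $7(s+1)$ rows such that the following holds for every $z\in\R^n$ with $\|z\|_2\le M^2$. The output of the sketch on $z$ is within total variation distance $O(1/M)$ of the output of $\calA$ on a random admissible stream. This stream is independent of the coins of $\calA$, and its frequency vector $x'$ satisfies $\|x'/K-z\|_\infty\le M^{-4}$.
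\end{lemma}

If $s>n$, the identity matrix suffices, so assume $s\le n$. Let $T=M^2$, let $y_1,\ldots,y_T$ be independent standard Gaussian vectors in $\R^n$, and let $Y=\sum_ty_t$. The stream consists of the $T+1$ blocks
\begin{equation}\label{eq:blocks}
\lfloor KM^3y_1\rfloor,\ \ldots,\ \lfloor KM^3y_T\rfloor,\ \lfloor Kz-KM^3Y\rfloor,
\end{equation}
each written as $n$ updates. Its frequency vector is within $T+1\le KM^{-4}$ of $Kz$ in every coordinate. The stream is admissible when $\|y_t\|_\infty\le T$ for all $t$, which holds with probability $1-O(1/M)$. On inadmissible updates, extend the transitions of $\calA$ arbitrarily.

Fix the coins of $\calA$, and let $q=(q_1,\ldots,q_T)$ list its states after each of the first $T$ blocks. Observing a given $q$ means that each $y_t$ lies in the set $E_t$ of vectors whose block moves $q_{t-1}$ to $q_t$, where $q_0$ is the initial state. So the $y_t$ are independent given $q$, and $\Pr[q]=\prod_t\Pr[y_t\in E_t]$. Call $q$ \emph{typical} if $\Pr[q]\ge2^{-(s+1)T}$. There are at most $2^{sT}$ sequences, so $q$ is typical with probability at least $1-2^{-T}$.

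Fix a typical $q$, and define
\[
\phi_t(\theta)=\E\big[e^{\mathrm i\langle\theta,y_t\rangle}\mid q\big],\qquad\Gamma=\Big\{\theta\in\R^n:\sum_t|\phi_t(\theta)|\ge T/2\Big\}.
\]
The following is a Gaussian version of Chang's lemma~\cite{Cha02}.

\begin{lemma}\label{lem:chang}
There is a subspace $V$ of dimension at most $7(s+1)$ such that every $\theta\in\Gamma$ is within Euclidean distance $3$ of $V$.
\end{lemma}
\begin{proof}
Choose $\theta_1,\ldots,\theta_d\in\Gamma$ greedily, each at distance at least $3$ from the span of the earlier ones, until no choice is left. Let $V$ be their span. Choose phases $\alpha_{t,j}$ such that $Z_{t,j}=\cos(\langle\theta_j,y_t\rangle-\alpha_{t,j})$ has mean $|\phi_t(\theta_j)|$ given $q$, and let $Z=\sum_{t,j}Z_{t,j}$. By Jensen's inequality,
\[
\E e^{Z/2}\ge\Pr[q]\cdot e^{\E[Z\mid q]/2}\ge2^{-(s+1)T}e^{dT/4}.
\]
Now drop the conditioning on $q$. Given $\langle\theta_{j'},y_t\rangle$ for all $j'<j$, the variable $\langle\theta_j,y_t\rangle$ is Gaussian with variance at least $9$. So $Z_{t,j}\in[-1,1]$ has conditional mean at most $e^{-9/2}<0.02$. Applying Hoeffding's lemma to one term at a time gives $\E e^{Z/2}\le e^{(0.01+0.125)dT}$. Comparing the two bounds, $0.115\,d\le(s+1)\ln2$.
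\end{proof}

We next show that small shifts orthogonal to $V$ are hidden by $Y$.

\begin{lemma}\label{lem:shift}
If $v\perp V$ and $\|v\|_2\le1/M$, then given $q$, the laws of $Y$ and $Y+v$ are within total variation distance $O(1/M)$.
\end{lemma}
\begin{proof}
Assume $v\ne0$ and let $u=v/\|v\|_2$. Let $f$ be the density of $Y$ given $q$, so that its Fourier transform is $\prod_t\phi_t$. Fix a Schwartz function $\chi$ on $\R$ whose Fourier transform $\hat\chi$ takes values in $[0,1]$ and equals $1$ on $[-3,3]$. Let $f^*(y)=\int f(y-ru)\chi(r)\,dr$. Then
\[
\|f^*-f^*(\cdot-v)\|_1\le\|v\|_2\cdot\|\chi'\|_1=O(1/M).
\]

The Fourier transform of $f-f^*$ is $(1-\hat\chi(\langle\theta,u\rangle))\prod_t\phi_t(\theta)$. It vanishes on $\Gamma$, where $|\langle\theta,u\rangle|\le3$ by Lemma~\ref{lem:chang}. Since $q$ is typical, some $t_0$ has $\Pr[y_{t_0}\in E_{t_0}]\ge2^{-(s+1)}$. The density of $y_{t_0}$ given $q$ is then at most $2^{s+1}$, and so is its squared $L_2$ norm. For $\theta\notin\Gamma$, the inequality of arithmetic and geometric means gives
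\[
\prod_{t\ne t_0}|\phi_t(\theta)|\le\left(\frac{T}{2(T-1)}\right)^{T-1}\le6\cdot2^{-T}.
\]
Plancherel's theorem therefore yields $\|f-f^*\|_2\le6\cdot2^{(s+1)/2-T}$.

By the Cauchy--Schwarz inequality, the integral of $|f-f(\cdot-v)|$ over the cube $[-T^2,T^2]^n$ is at most $O(1/M)+2(2T^2)^{n/2}\|f-f^*\|_2$. The integral over the rest of $\R^n$ is at most
\[
2\Pr\big[\|Y\|_\infty>T^2-1\mid q\big]\le2^{(s+1)T}\cdot4n\,e^{-(T^2-1)^2/(2T)}.
\]
Both bounds are $O(1/M)$, because $s\le n\le M$ and $T=M^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
The sketch draws the coins of $\calA$ and the sequence $q$. If $q$ is typical, the rows of $A$ are an orthonormal basis of $V$, enlarged to a line if $V=\{0\}$. Otherwise the sketch is arbitrary. From $Az$, the decoder computes the orthogonal projection $z'$ of $z$ onto the row space and draws $Y$ from its law given $q$. It then runs $\calA$ from the state $q_T$ on the block $\lfloor Kz'-KM^3Y\rfloor$.

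The last block of \eqref{eq:blocks} equals $\lfloor Kz'-KM^3(Y-v)\rfloor$, where $v=(z-z')/M^3$ is orthogonal to $V$ and has length at most $1/M$. By Lemma~\ref{lem:shift}, the two outputs are within distance $O(1/M)$. Conditioning the stream on being admissible adds $O(1/M)$.
\end{proof}

For norms, this gives the sketch required by Theorem~\ref{thm:tester}.

\begin{corollary}\label{cor:gap}
If $s=\Space(N,D)$ and $\eps\in[1/M,1]$, then a linear sketch with $O(s)$ rows solves $\Gap((1+\eps)D)$ with error at most $0.01$.
\end{corollary}
\begin{proof}
Reduce the error of the streaming algorithm to $0.005$ by taking the median of $O(1)$ copies, and apply Lemma~\ref{lem:linear}. Answer \BIG{} if the estimate exceeds $KD(1+\eps/2)$.

Suppose that $\|z\|_2\le M^2$. Then $N(x'/K-z)\le nM\cdot M^{-4}\le\eps/4$. A correct estimate is thus at most $KD(1+\eps/4)$ when $N(z)\le1$, and at least $KD(1+3\eps/4)$ when $N(z)\ge(1+\eps)D$.

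To handle longer vectors, add a Gaussian row $g$ and also answer \BIG{} if $|\langle g,z\rangle|>M$. This happens with probability at most $1/M$ if $N(z)\le1$, since then $\|z\|_2^2\le n$. It happens with probability at least $1-1/M$ if $\|z\|_2>M^2$. The total error is $0.005+O(1/M)$.
\end{proof}

\subsection{The Equivalence}
We now combine the two reductions and search over the scale of the norm.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{From space to samples.} Let $s=\Space(N,D)$, $\eps_0=\eps/10$, and $D'=(1+\eps_0)^2D$. Corollary~\ref{cor:gap} and Theorem~\ref{thm:tester} give a tester for $\Gap(D')$ with $m=O(s^3\eps^{-4}\log n)$ samples. To run it on $x/\rho$, we use the query $(\rho,w)$.

A nonzero frequency vector has $1\le N(x)\le M^{30}$. Let $\rho_j=(1+\eps_0)^j/D'$ for $0\le j\le J$, where $J=O(\eps^{-1}\log M)$ is the least index with $\rho_J\ge M^{30}$. For each $j$, take the majority answer of $O(\log M)$ independent testers on $x/\rho_j$. With probability at least $0.9$, the answer is correct for every $j$ at which $x/\rho_j$ is an input of $\Gap(D')$.

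Let $j$ be the least index with answer \SMALL. It exists because $N(x)\le\rho_J$, and it is $0$ exactly when $x=0$, in which case we output $0$. Otherwise $\rho_{j-1}<N(x)<D'\rho_j$, and we output $D'\rho_j$. This is a $(1+\eps_0)^3D$-approximation, and $(1+\eps_0)^3\le1+\eps$. The number of queries is $O(s^3\eps^{-5}\log^3M)$, and all of them are chosen in advance.

\emph{From samples to space.} By taking a median, we may assume that the estimator succeeds with probability $0.9$. If it makes more than $n$ queries, we store $x$ in $O(n\log M)$ bits. Otherwise, multiply each query by a large fixed power of $M$ and round it to integers. This changes the law of its answer by at most $M^{-10}$ in total variation.

For each query $w$, run an independent perfect $L_2$ sampler on a universe padded to size $M+1$. Feed it the update $(0,w_0)$, and then the update $(i,w_i\Delta)$ for each update $(i,\Delta)$ of the stream. By Theorem~\ref{thm:samplers}, $O(\log^4M)$ bits make its failure probability and total variation error at most $M^{-10}$. The list of answers is then within distance $O(1/M)$ of the ideal one.
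\end{proof}

The streaming algorithm in this proof does not need free randomness. There are $2^{O(n\log M)}$ frequency vectors, so by Newman's argument~\cite{New91} the estimator can choose its coins from a fixed list of $O(n\log M)$ strings, at an additional error of $0.01$. Storing the choice takes $O(\log M)$ bits.

\section{Adaptive Sampling for General Problems}
Without convexity, we cannot use other inputs as noise. We instead learn the leverage scores of $x$ over several rounds, lowering an artificial noise level by a factor of two in each round. This way of refining leverage scores is due to \cite{LMP13,KLMMS14}.

Let $(A,F)$ be the sketch of Lemma~\ref{lem:linear}, and let $k=7(s+1)$. For a constant $c$ that is large in terms of $\delta$, set
\[
J=\lceil6\log_2M\rceil,\qquad\eta=\frac{\eps}{8\sqrt{\ln M}},\qquad\lambda=\left\lceil\frac{ckJ}{\eta^2}\right\rceil,\qquad B_j=2^{-j}M^2I.
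\]
Algorithm~\ref{alg:adaptive} maintains an estimate $\hat C_j$ of the matrix $C_j=B_j+\eta^2\Sigma(x^2)$.

\begin{algorithm}[htb]
\caption{Simulation of a turnstile algorithm by adaptive sampling}
\label{alg:adaptive}
\begin{algorithmic}[1]
\Require Sampling access to $x\in[-M,M]^n$
\State Draw the sketch $(A,F)$ and let $\hat C_0\gets B_0$
\For{$j=1,\ldots,J$}
\State Define $w_i>0$ by $w_i^2=16\,a_i^\top\hat C_{j-1}^{-1}a_i+M^{-3}$
\State Draw $\lceil cJ\lambda(64k/\eta^2+2)\rceil$ samples with the query $(1,w)$
\If{the anchor appears fewer than $\lambda$ times} \Return an arbitrary output \EndIf
\State Let $c_i$ be the count of $i$ before the $\lambda$-th anchor, and let $\hat v_i\gets c_i/(\lambda w_i^2)$
\State $\hat C_j\gets B_j+\eta^2\Sigma(\hat v)$
\EndFor
\State Draw $y\sim\calD_{B_J}(\hat v)$ and \Return $F(y)$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
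The algorithm makes $O(s^2\eps^{-4}\log^5M)$ queries in $J$ rounds. Its weights are in the allowed range because $\hat C_j\succeq B_J$.

We claim that with probability $1-O(1/c)$, no round stops early and $\frac14C_j\preceq\hat C_j\preceq4C_j$ for all $j$. The inequalities hold for $j=0$, since $\Sigma(x^2)\preceq M^2I$. Suppose they hold for $j-1$. Then
\[
\|w\odot x\|_2^2\le64\tr\big(C_{j-1}^{-1}\Sigma(x^2)\big)+1\le64k/\eta^2+1,
\]
so round $j$ stops early with probability at most $1/(cJ)$.

Let $G$ be the variable of Lemma~\ref{lem:poisson} for this round, with sampling continued if necessary. It lies in $[\frac12,2]$ with probability at least $1-4/\lambda$. In that case, $C=B_j+\eta^2\Sigma(Gx^2)$ satisfies
\[
\tfrac12C_j\preceq C\preceq2C_j\qquad\text{and}\qquad C\succeq\tfrac14C_{j-1}\succeq\tfrac1{16}\hat C_{j-1}.
\]
Hence $w_i^2\ge a_i^\top C^{-1}a_i$, and Lemma~\ref{lem:simulate} applies with $v=Gx^2$ and $\kappa\le1/(cJ)$. By part (i) and Markov's inequality, $\frac12C\preceq\hat C_j\preceq\frac32C$ with probability at least $1-4\kappa$. This gives the inequalities for $j$, and a union bound over the rounds proves the claim.

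Now apply part (ii) of Lemma~\ref{lem:simulate} in the last round. The output is within total variation distance $O(1/\sqrt c)$ of $F(Az)$, where
\[
z=\sqrt G\,|x|\odot(\sigma+\eta g)+2^{-J/2}Mg'
\]
is independent of the sketch. With probability $1-O(1/c+1/M)$, we have $|\sqrt G-1|\le\eps/4$, $\eta\|g\|_\infty\le\eps/4$, and $\|g'\|_\infty\le M/2$. Since $2^{-J/2}M\le M^{-2}$, this event implies $\big||z_i|-|x_i|\big|\le\eps|x_i|+1/(2M)$ for all $i$, and $\|z\|_2\le M^2$. Condition $z$ on this event and apply Lemma~\ref{lem:linear}. The total distance is $O(1/\sqrt c+1/M)\le\delta$.
\end{proof}

\section{Lower Bounds from Property Testing}
If all coordinates have comparable magnitudes, an $L_2$ sample can be produced by reading a few of them. We use this to simulate a sampling estimator by a non-adaptive query algorithm.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For $u,v\in\R^n$, define the monotone norm
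\[
N_\calP(u,v)=\|u\|_1+\|v\|_1+\max_{z\in\calP}\sum_{i\in[n]}\big(z_i|u_i|+(1-z_i)|v_i|\big).
\]
It lies between the $\ell_1$ norm and twice the $\ell_1$ norm. Encode $y\in\{0,1\}^n$ as $x=(u,v)$ with $u_i=1+y_i$ and $v_i=2-y_i$. The $i$-th term of the sum is $2$ if $y_i=z_i$ and $1$ otherwise. Hence $N_\calP(x)=5n-\operatorname{dist}(y,\calP)$.

Let $s=\Space(N_\calP,1+\eps/20)$. The proof of Theorem~\ref{thm:main} gives an estimator with $m=\tO(s^3)$ queries that returns a $(1+\eps/5)$-approximation with probability $0.9$. This determines the distance within $\eps n$.

To answer a query $w$, propose the anchor with probability proportional to $w_0^2$, and an index $i\ge1$ with probability proportional to $4w_i^2$. Accept the anchor always, and accept $i$ with probability $x_i^2/4\ge1/4$, which requires one bit of $y$. An accepted proposal has the correct law, and the proposals do not depend on $y$. With $O(\log m)$ proposals per query, all queries are answered with probability at least $0.99$. Therefore $q=O(m\log m)=\tO(s^3)$.
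\end{proof}

For an example with $q=\Omega(n)$, let $\calP$ be a linear code of rate $1/2$ whose dual has minimum distance $\Omega(n)$, and let $\eps$ be a small constant. A random codeword and a random string have the same law on any set of positions smaller than the dual distance. However, a random string is at distance $\Omega(n)$ from $\calP$ with high probability.

\section{Additional Applications}
In both applications, we take the tester for $\Gap(D')$ from the proof of Theorem~\ref{thm:main} and change how its samples are supplied.

\subsection{Subsets Revealed After the Stream}
Discarding the samples outside $Q$ leaves samples from $x_Q$. What needs proof is that enough samples remain.

\begin{proof}[Proof of Theorem~\ref{thm:subset}]
We show how to run the $(\lambda,m)$-tester on $x_Q/\rho$. Draw its weights $w$, and take $\lceil10^4m/\alpha^2\rceil$ samples from $x$ with the query $(\rho,w)$. Once $Q$ is known, delete the samples outside $Q\cup\{0\}$ and give the rest to the tester in order. If they run out before the tester has read $m$ samples or $\lambda$ anchors, answer \BIG. The surviving samples have the law required for $x_Q/\rho$, so the error on large inputs is at most $0.1$.

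Suppose that $N(x_Q)\le\rho$. Then $y=\alpha x/\rho$ has $N(y)\le1$. Call $w$ \emph{bad} if $1+\|w\odot y\|_2^2>100m/\lambda$. With a bad $w$, the tester on $y$ would see at most $\lambda/100$ anchors in expectation, so it would answer \BIG{} with probability at least $0.99$. Its error on $y$ is at most $0.1$, so $w$ is bad with probability at most $0.102$.

If $w$ is not bad, then $1+\|w\odot x/\rho\|_2^2\le100m/(\lambda\alpha^2)$. By Lemma~\ref{lem:poisson} and Markov's inequality, our samples then contain $\lambda$ anchors with probability at least $0.99$. The total error is at most $0.1+0.102+0.01<1/4$.

Majority votes, the search over $\rho$, and the streaming implementation are as in the proof of Theorem~\ref{thm:main}. The number of samples grows by a factor $O(1/\alpha^2)$.
\end{proof}

\subsection{Powers of the Frequency Vector}
An $L_2$ sample from $|x|^p$ is an $L_{2p}$ sample from $x$. For $p>1$, this is the range covered by the sampler of \cite{WXZ25}.

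\begin{proof}[Proof of Theorem~\ref{thm:power}]
The tester of Theorem~\ref{thm:tester} is correct on all real inputs, so we may run it on $|x|^p/\rho$. For a nonzero frequency vector, $1\le N(|x|^p)\le M^{28p+2}$. The search over $\rho$ therefore uses $\tO(s^3/\eps^5)$ samples in total. If this exceeds $n$, we store $x$.

Otherwise, each sample must return the anchor with probability proportional to $\rho^2$, and an index $i$ with probability proportional to $w_i^2|x_i|^{2p}$. This is an $L_{2p}$ sample from the vector
\[
\big(\rho^{1/p},\ w_1^{1/p}x_1,\ \ldots,\ w_n^{1/p}x_n\big).
\]
The multipliers and their reciprocals are bounded by $\poly(n)$. After scaling and rounding them as before, we can feed this vector to a perfect $L_{2p}$ sampler. By Theorem~\ref{thm:samplers}, each sample takes $\tO(n^{\max\{0,1-1/p\}})$ bits with polynomially small error.
\end{proof}

\end{document}
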